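\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\RR{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\Hcal{\mathcal H}
\newcommand\Ocal{\mathcal O}
\newcommand\Ecal{\mathcal E}
\newcommand\Gcal{\mathcal G}
\newcommand\Mt{\widetilde M}
\newcommand\Nt{\widetilde N}
\newcommand\ut{\widetilde u}
\DeclareMathOperator\dive{div}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\TV{TV}

\begin{document}

\title{The optimal convergence rate of the finite volume method\\
for conservation laws on spacetimes with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
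We consider scalar conservation laws defined by a geometry-compatible flux field of $n$-forms on a spacetime with boundary, and the monotone finite volume schemes whose convergence was proved by Giesselmann and LeFloch. For initial and boundary data of bounded variation, we show that the $L^1$ error on every time slice is $O(h^{1/2}+\kappa)$. Here $h$ is the size of a non-degenerate, unstructured triangulation and $\kappa$ measures the bending of its faces; $\kappa=O(h)$ for faces of bounded curvature. Both terms are sharp. For nonlinear equations on unstructured meshes, the rates previously available were $h^{1/4}$ without a boundary and $h^{1/6}$ with one, even in Euclidean space. The slices may have Lipschitz boundary, and no convexity is required of the flux. The proof compares the scheme with a nonlocal regularization whose entropy dissipation, together with that of the scheme, absorbs the consistency error.
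\end{abstract}

\section{Introduction}

The theory of entropy solutions \cite{Kruzkov} was carried over to Riemannian manifolds by Ben-Artzi and LeFloch \cite{BL}. LeFloch and Okutmustur \cite{LO} then formulated it without a metric, for the equation
\begin{equation}\label{claw}
d(\omega(u))=0,
\end{equation}
in which $\omega=\omega(u)$ is a family of $n$-forms on an $(n+1)$-manifold $M$ and $u:M\to\RR$ is the unknown. The Euclidean equation $\del_tu+\dive f(t,x,u)=0$ is a special case. Giesselmann and LeFloch \cite{GL} treated spacetimes whose slices have a boundary. They introduced a finite volume method based on total fluxes and proved that it converges to the entropy solution, without a rate. Our objective is to determine the rate.

For monotone schemes on Cartesian grids and data of bounded variation, Kuznetsov \cite{Kuz} proved an $L^1$ error bound of order $h^{1/2}$, and this order is optimal \cite{TT,Sabac}. His argument uses a total variation bound on the discrete solution, which can fail on unstructured meshes \cite{Despres}. On such meshes, Cockburn, Coquel and LeFloch \cite{CCL94} and Vila \cite{Vila} obtained the order $h^{1/4}$; see also \cite{EGH}. The same order was reached on closed Riemannian manifolds in \cite{LNO}, and Kuznetsov's method was adapted to \eqref{claw} in \cite{ALN}. For the boundary value problem in polygonal domains, Ohlberger and Vovelle \cite{OV} obtained $h^{1/6}$. The order $h^{1/2}$ is the one seen in computations. It has been proved on certain non-Cartesian grids \cite{CGY}, for one-dimensional boundary problems with monotone flux \cite{BR}, and, on general meshes, for \emph{linear} transport by Merlet and Vovelle \cite{MV} and Delarue and Lagouti\`ere \cite{DL}. To our knowledge the nonlinear case has remained open, with or without a boundary.

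Our main result, Theorem~\ref{main}, settles this case. For initial and boundary data $u_B$ of bounded variation, it gives
\begin{equation}\label{intro}
\sup_{0\le t\le T}\|u^h-u\|_{L^1(\Hcal_t)}\le C\,(1+\TV(u_B))\,(h^{1/2}+\kappa),
\end{equation}
where $\Hcal_t$ are the time slices and $\kappa$ is the quantity that the curvature condition of \cite{GL} requires to tend to zero. Neither term can be improved. For merely bounded data we obtain convergence, with a rate given by their $L^1$ modulus of continuity. The slices may be Lipschitz, so that polyhedral domains are covered. The quasi-uniformity of the mesh and the restriction on its change in time, both assumed in \cite{GL}, are not needed. We do keep the geometric compatibility of the flux, and we replace the counting conditions of \cite{GL} by the usual non-degeneracy of each cell.

The idea is best seen on a formal model. Think of the scheme as $\del_tu+\dive f(u)=h\dive(A\nabla u)$, where $0\le A\le I$ is a symmetric matrix with no regularity. Instead of the exact solution, compare $u$ with the solution of $\del_tv+\dive f(v)=\eps\Delta v$. After doubling the variables, the consistency error becomes a term $hA\nabla u(x)\cdot\nabla v(y)$ carried by the set $\{u(x)=v(y)\}$. The same set carries the dissipation terms $hA\nabla u\cdot\nabla u$ and $\eps|\nabla v|^2$, which dominate it when $\eps\ge h$. What remains involves the total variation of $v$ only.

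Two further points are needed for the actual scheme. First, the discrete solution jumps over whole intervals of values, while the dissipation of $v$ is available only at their endpoints. Lemma~\ref{key} shows that this suffices. Second, boundary layers prevent us from mollifying $v$ up to the boundary. We use instead the maximum and the minimum of $v$ and of an inward translate of $v$, and Lemma~\ref{comp} shows that these are almost super- and subsolutions.

Several ingredients come from earlier work. Playing two dissipation terms against a cross term goes back to the uniqueness theory for degenerate parabolic equations \cite{Carrillo,CP}. Error estimates that avoid any regularity of the numerical solution were advocated by Cockburn and Gremaud \cite{CG}. We work level by level, as in the kinetic formulation \cite{LPT}. Our regularization is a nonlocal Lax--Friedrichs operator, similar to the models of Du, Huang and LeFloch \cite{DHL}. The convex decomposition of the scheme is taken from \cite{Tadmor,CCL94,GL}, and the dissipation on a face is that of Osher's E-schemes \cite{Osher}.

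Section~\ref{sec2} describes the problem and the scheme and states the results. Section~\ref{sec3} constructs the regularization and the barriers. In Section~\ref{sec4} we derive the local estimates for the associated entropies and prove well-posedness. The error estimate is proved in Section~\ref{sec5}, and its sharpness in the appendix.

\section{Conservation laws and their discretization}\label{sec2}

\subsection{Entropy solutions}

Let $\Nt$ be a closed, oriented, smooth $n$-manifold and let $N\subset\Nt$ be the closure of a Lipschitz domain. Thus, near each boundary point and in some smooth chart, $N$ is the region above a Lipschitz graph. We allow $N=\Nt$. A compact oriented manifold with smooth boundary is such a domain in its double, and a bounded Lipschitz domain of $\RR^n$ is one in a torus. We set
\[
\Mt=\RR\times\Nt,\quad M=[0,T]\times N,\quad \Hcal_t=\{t\}\times N,\quad
\del^0M=[0,T]\times\del N,\quad \Sigma=\Hcal_0\cup\del^0M .
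\]
The flux field is a smooth family $\omega(\xi)$ of $n$-forms on $\Mt$. We assume that it is geometry-compatible and that the slices are spacelike:
\begin{equation}\label{hyp}
(d\omega)(\xi)=0,\qquad dt\wedge\del_u\omega(\xi)>0\qquad\text{on }M.
\end{equation}
The initial and boundary data form one measurable function $u_B:\Sigma\to[-a,a]$. All states $\xi,k,\dots$ below belong to $[-a,a]$.

We fix an auxiliary product metric on $\Mt$. We write $|x-y|$ for the distance, $B(x,s)$ for open balls, and $|K|$, $|e|$ for volumes and areas. Define the vector field $X(x,\xi)$ by $\del_u\omega(\xi)=\iota_{X(\cdot,\xi)}d\mathrm{Vol}$ and put $X^0=dt(X)$. Then $\dive X(\cdot,\xi)=0$ on $M$. After changing $X$ away from $M$, we may assume that $X^0\ge c_0>0$ on $\Mt$ and that $X=\del_t$ for large $|t|$.

We express the boundary condition of \cite{BLN} in the weak form of \cite{Otto,Vovelle}. Here $\vee$ and $\wedge$, applied to numbers, denote the maximum and the minimum.

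\begin{definition}\label{sol}
A measurable function $u:M\to[-a,a]$ is an {\rm entropy solution} with data $u_B$ if there is a constant $C_u$ such that, for every $k$ and every $0\le\psi\in C_c^\infty(\Mt\cap\{t<T\})$,
\begin{equation}\label{ent}
\begin{aligned}
\int_M\int_k^{u\vee k}X\cdot\nabla\psi\,d\xi\,dx+C_u\int_\Sigma\psi\,(u_B-k)_+&\ge0,\\
\int_M\int_{u\wedge k}^{k}X\cdot\nabla\psi\,d\xi\,dx+C_u\int_\Sigma\psi\,(k-u_B)_+&\ge0 .
\end{aligned}
\end{equation}
A Young measure $(\mu_x)_{x\in M}$ on $[-a,a]$ is an {\rm entropy measure-valued solution} \cite{DiPerna} if \eqref{ent} holds with the inner integrals averaged against $d\mu_x(u)$.
\end{definition}

When $\del N$ is smooth, the solution constructed in \cite{GL} is of this kind. Indeed, it takes values in $[-a,a]$. Let $\tau_k$ be the weak outward trace on $\Sigma$ of $\Omega_k=\omega(u\vee k)-\omega(k)$. Since $d\Omega_k\le0$, we have $\int_Md\psi\wedge\Omega_k\ge\int_\Sigma\psi\tau_k$. The boundary inequality of \cite{GL} gives $\tau_k\ge0$ on $\{u_B<k\}$, and $|\tau_k-\tau_{k'}|\le C|k-k'|$. Hence $\tau_k\ge-C(u_B-k)_+$, which yields the first line of \eqref{ent}. The second is symmetric.

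\subsection{Triangulations and numerical flux functions}

We recall the scheme of \cite{GL}. Given times $0=t_0<t_1<\dots<t_J=T$, each slab $M\cap\{t_j<t<t_{j+1}\}$ is divided into finitely many Lipschitz cells $K$. The boundary of $K$ consists of an inflow face $e_K^-\subset\Hcal_{t_j}$, an outflow face $e_K^+\subset\Hcal_{t_{j+1}}$, and a finite set $\del^0K$ of vertical faces, which meet each slice in a null set. Each inflow face lies in $\Hcal_0$ or is the outflow face of another cell. Each $e\in\del^0K$ lies in $\del^0M$ or is shared with a cell $K_e$ of the same slab. We set $h_K=\operatorname{diam}K$ and $h=\max h_K$.

The total fluxes are $q_K^\pm(\xi)=\int_{e_K^\pm}i^*\omega(\xi)$, oriented so as to be increasing, and $q_{K,e}(\xi)=\int_ei^*\omega(\xi)$, oriented by the outward normal $n_K$. Thus $q_{K,e}'=\int_eX\cdot n_K$. For each $e\in\del^0K$ we are given a numerical flux $Q_{K,e}(\xi,\xi')$, nondecreasing in $\xi$ and nonincreasing in $\xi'$, with
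\[
Q_{K,e}(\xi,\xi)=q_{K,e}(\xi),\qquad Q_{K_e,e}(\xi',\xi)=-Q_{K,e}(\xi,\xi').
\]
When $e\subset\del^0M$, the cell $K_e$ is fictitious and the last identity is a definition.

The scheme assigns a value to each inflow and outflow face. If $u_K$ and $u_K^+$ are the values on $e_K^-$ and $e_K^+$, it reads
\begin{equation}\label{scheme}
q_K^+(u_K^+)=q_K^-(u_K)-\sum_{e\in\del^0K}Q_{K,e}(u_K,u_{K_e}).
\end{equation}
On each face contained in $\Sigma$, let $u_B^h$ be the mean of $u_B$ with respect to a fixed density $\alpha_B$, bounded above and below by positive constants. These means provide the initial values and the values in the fictitious cells. The approximate solution $u^h$ equals $u_K$ in $K$, and equals the face values on the slices $\Hcal_{t_j}$.

We assume that $Q_{K,e}$ is $\ell_e$-Lipschitz in each variable and that, for some constant $C_0$ and all cells,
\begin{gather}
\ell_e\le C_0|e|,\qquad \sum_{e\in\del^0K}\ell_e\le\frac12\inf_\xi\,(q_K^+)'(\xi),\label{CFL}\\
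h_K\sum_{e\in\del^0K}|e|\le C_0|K|,\qquad \sup_t|K\cap\Hcal_t|\le C_0|e_K^-| .\label{mesh}
\end{gather}
The second inequality in \eqref{CFL} follows from the CFL condition of \cite{GL}. For prisms $K=(t_j,t_{j+1})\times S$, condition \eqref{mesh} holds when $|\del S|\operatorname{diam}S\le C|S|$ and $t_{j+1}-t_j\le C\operatorname{diam}S$. No lower bound on the cell sizes or on the time steps is imposed.

Finally, choose a probability measure $\pi_e$ on each vertical face, for instance the normalized area. On $\del^0M$ we always make that choice. Set
\begin{equation}\label{kappa}
\kappa=\max_{e\not\subset\del^0M}\ \sup_\xi\ \frac1{|e|}\,
\big\|X(\cdot,\xi)\cdot n_K\,dS-q_{K,e}'(\xi)\,\pi_e\big\|,
\end{equation}
where $\|\cdot\|$ is the total variation of a measure on $e$. If, in fixed charts, the normal varies by $O(h^\alpha)$ along each interior vertical face, with $0<\alpha\le1$, then $\kappa=O(h^\alpha)$ for the normalized area. The curvature condition of \cite{GL} amounts to $\kappa\to0$.

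\subsection{Main results}

The first statement extends to Lipschitz slices the existence and uniqueness results of \cite{GL}. It is a by-product of the method.

\begin{theorem}[Well-posedness]\label{wp}
Under \eqref{hyp}, there is a unique entropy solution $u$ with data $u_B$. It belongs to $C([0,T];L^1(N))$, and every entropy measure-valued solution is the Dirac mass at $u$.
\end{theorem}

We measure the regularity of the data by
\[
\varpi(s)=s^{-n}\iint_{x,x'\in\Sigma,\ |x-x'|\le s}|u_B(x)-u_B(x')| .
\]
By continuity of translations in $L^1$, applied in Lipschitz charts of $\Sigma$, we have $\varpi(s)\to0$ as $s\to0$. If $u_B$ has bounded variation on $\Hcal_0$ and on $\del^0M$, then $\varpi(s)\le Cs(1+\TV(u_B))$. No compatibility between the initial and the boundary data is needed for this.

\begin{theorem}[Optimal error estimate]\label{main}
Assume \eqref{hyp}, \eqref{CFL} and \eqref{mesh}. Then \eqref{scheme} defines $u^h:M\to[-a,a]$, and
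\begin{equation}\label{err}
\sup_{0\le t\le T}\|u^h-u\|_{L^1(\Hcal_t)}\le C\big(\eta+\varpi(C'\eta)\big),\qquad \eta=h^{1/2}+\kappa .
\end{equation}
The constants $C,C'$ depend only on $M$ and its metric, $\omega$, $a$, $\alpha_B$ and $C_0$. In particular, $u^h\to u$ for all bounded data as $h,\kappa\to0$, and \eqref{intro} holds for data of bounded variation.
\end{theorem}

\section{A nonlocal regularization}\label{sec3}

We use a small parameter $\delta\in(0,\delta_0]$, and we always set
\[
\eps=\delta^2 .
\]
A large parameter $\Lambda$ will be fixed in terms of $M,\omega,a,C_0$. The constants $C,c,\delta_0$ may depend on $\Lambda$, but not on $\delta$, on $u_B$, or on the triangulation. Constants written $C_*$ are also independent of $\Lambda$.

\subsection{Inward flows and extension of the data}

Let $\Ocal=(0,\infty)\times\operatorname{int}N$, $\Gamma=\del\Ocal$ and $\Gamma^\sigma=\{\dist(\cdot,\Gamma)\le\sigma\}$. We extend $u_B$ by zero to $\Gamma$. Since $\Gamma$ is Lipschitz,
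\begin{equation}\label{ahl}
|\Gamma\cap B(x,s)|\simeq s^n,\qquad |\Gamma^\sigma\cap B(x,s)|\le C\sigma s^n
\qquad(x\in\Gamma,\ 0<\sigma\le s\le1).
\end{equation}
There are finitely many smooth, time-independent vector fields $Y_i$, $i=0,1,\dots$, which span every tangent space, satisfy $dt(Y_i)>0$, and whose flows obey
\begin{equation}\label{inward}
\dist\big(\Psi_s^i(\Ocal),\Mt\setminus\Ocal\big)\ge3s\qquad\text{for small }s>0 .
\end{equation}
To obtain them, patch the upward directions of the graph charts of $\del N$ by a partition of unity. This gives a field $Y$ on $\Nt$ that points uniformly into $N$. Then take $\del_t+Y$, together with small perturbations of it in a spanning set of directions, and multiply them by a large constant.

Put $A=1+\max_i\|Y_i\|_\infty$, $A'=10A^2$, and
\[
\Ecal=\delta+\varpi(3A'\delta).
\]
For $y\in\Gamma^{A'\delta}$, let $b(y)$ be the mean of $u_B$ over $\Gamma$ with the weight $(2A'\delta-|\cdot-y|)_+$. Elsewhere we set $b=0$; these values will play no role. With $\beta(x)=\delta^{-n}\int_{\Gamma\cap B(x,3A'\delta)}|u_B-u_B(x)|$, we get from \eqref{ahl}
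\begin{equation}\label{b1}
|b(y)-u_B(x)|+\delta|\nabla b(y)|\le C\beta(x)\quad(x\in\Gamma,\ |x-y|<A'\delta),
\qquad \int_\Gamma\beta\le C\Ecal .
\end{equation}
Let $b^\sharp(y)=\sup_{B(y,A'\delta/2)}|\nabla b|$. We average \eqref{b1} over $x\in\Gamma\cap B(y,A'\delta/2)$, and use Fubini's theorem and \eqref{ahl}. This gives
\begin{equation}\label{b2}
\int_{\Gamma^\sigma}b^\sharp\le C\sigma\,\Ecal/\delta\qquad(0<\sigma\le A'\delta/4).
\end{equation}

\subsection{The regularized problem}

Fix a smooth, radial probability density $\varphi$ supported in the open unit ball of $\RR^{n+1}$, and let $\gamma=\int z_1^2\varphi\,dz$. For $z\in T_y\Mt$, write $y_z=\exp_y(\eps z)$. Given a vector field $Z$ and a number $\theta\ge0$, define
\[
L_{Z,\theta}F(y)=\frac1\eps\int\big(\theta-\gamma^{-1}Z(y)\cdot z\big)\big(F(y)-F(y_z)\big)\varphi(z)\,dz .
\]
Let $\hat z$ be the velocity at time $\eps$ of the geodesic $s\mapsto\exp_y(sz)$. By Liouville's theorem, the involution $(y,z)\mapsto(y_z,-\hat z)$ preserves $\varphi(z)\,dz\,dy$. The adjoint operator is therefore
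\begin{equation}\label{adj0}
L^*_{Z,\theta}\psi(y)=\frac1\eps\int\Big(\theta\psi(y)-\psi(y_z)\big(\theta+\gamma^{-1}Z(y_z)\cdot\hat z\big)\Big)\varphi(z)\,dz .
\end{equation}
Taylor's formula along the geodesic, with $\int z\varphi=0$ and $\int z\otimes z\,\varphi=\gamma I$, gives
\begin{equation}\label{adj}
\big|L^*_{Z,\theta}\psi+\dive(\psi Z)\big|(y)\le C_*\,\eps\,(\theta+\|Z\|_{C^2})\,\|\psi\|_{C^2(B(y,\eps))}.
\end{equation}

We take $\Lambda$ so large that $w(y,z,\xi):=\Lambda-\gamma^{-1}X(y,\xi)\cdot z$ lies in $[\Lambda/2,2\Lambda]$ for $|z|\le1$. We set $L_\xi=L_{X(\cdot,\xi),\Lambda}$ and, for measurable $v:\Mt\to[-a,a]$,
\begin{equation}\label{L}
Lv(y)=\int_{-a}^aL_\xi\one_{\{\xi<v\}}(y)\,d\xi=\frac1\eps\int\int_{v(y_z)}^{v(y)}w(y,z,\xi)\,d\xi\,\varphi(z)\,dz .
\end{equation}
This operator vanishes on constants. It is monotone: if $v\le v'$ and $v(y)=v'(y)$, then $Lv'(y)\le Lv(y)$.

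\begin{lemma}[Existence]
There is $v:\Mt\to[-a,a]$ with $Lv=0$ in $\Ocal$, $v=b$ outside $\Ocal$, and $|\nabla v|\le C/\eps$ in $\Ocal$.
\end{lemma}

\begin{proof}
Since $\int w\varphi\,dz=\Lambda$, the equation $Lv(y)=0$ is equivalent to
\[
v(y)=-a+\frac1\Lambda\int\int_{-a}^{v(y_z)}w(y,z,\xi)\,d\xi\,\varphi(z)\,dz .
\]
The right-hand side is nondecreasing in $v$ and reproduces constants. Iterate it in $\Ocal$, starting from $-a$ and keeping $v=b$ outside. The iterates increase to a solution. Taking $y_z$ as the integration variable, we see that the right-hand side is $C/\eps$-Lipschitz in $y$.
\end{proof}

\subsection{Upper and lower barriers}

The next lemma provides both the total variation bound for $v$ and the treatment of the boundary. It rests on the near invariance of $\int|Lv|$ under the flows.

\begin{lemma}[Comparison with a translate]\label{comp}
Let $\Psi=\Psi_s^i$ with $0<s\le A\delta$, and set
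\[
v_1=v\circ\Psi^{-1},\quad V^+=v\vee v_1,\quad V^-=v\wedge v_1,\quad R=|Lv_1|-LV^++LV^- .
\]
Then $R\ge0$, $LV^+\ge-R$ and $LV^-\le R$ in $\Ocal$. If $1\le\lambda\le1/\delta$ and $\phi=\phi(t)$ is nonincreasing with $0\le\phi\le e^{-\lambda t}$, then
\begin{equation}\label{compeq}
\int_\Ocal\int_{V^-}^{V^+}L_\xi^*\phi\,d\xi\,dy+\int_\Ocal\phi R
\le Cs\Big(\int_\Ocal e^{-\lambda t}|\nabla v|+\frac\Ecal\delta\Big),
\end{equation}
where $C$ is independent of $\lambda$.
\end{lemma}

\begin{proof}
Step 1. In $\Ocal$ we have $Lv=0$, so monotonicity gives $LV^+\le(Lv_1)_+$ and $LV^-\ge-(Lv_1)_-$. Thus $R$ is the sum of the nonnegative functions $(Lv_1)_+-LV^+$ and $(Lv_1)_-+LV^-$. The first assertions follow.

At any point $y$, we can write $LV^+-LV^-=P_1-P_2$, where
\[
P_1=\frac\Lambda\eps|v-v_1|(y),\qquad P_2=\frac1\eps\int\int_{V^-(y_z)}^{V^+(y_z)}w\,d\xi\,\varphi\,dz .
\]
Also $|Lv-Lv_1|\le P_1+P_2$. Hence $LV^+-LV^-\le2P_1+|Lv_1|-|Lv|$. We use this outside $\Ocal$ and the definition of $R$ inside, to find
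\begin{equation}\label{point}
LV^+-LV^-+\one_\Ocal R\le|Lv_1|-|Lv|+\frac{2\Lambda}\eps\,\one_{\Mt\setminus\Ocal}\,|v-v_1| .
\end{equation}

Step 2. Let $\zeta=1\wedge(3-\dist(\cdot,\Ocal)/\eps)_+$, and integrate \eqref{point} against $\zeta\phi$. By \eqref{L},
\[
\int\zeta\phi\,(LV^+-LV^-)=\int\int_{V^-}^{V^+}L_\xi^*(\zeta\phi)\,d\xi\,dy .
\]
In $\Ocal$ we have $L_\xi^*(\zeta\phi)=L_\xi^*\phi$. Outside $\Ocal$, this function is bounded by $C/\eps$ and supported in $\Gamma^{4\eps}$. There $v=b$ and $v_1=b\circ\Psi^{-1}$, because $\Psi(\Ocal)\subset\Ocal$. By \eqref{b2},
\[
\frac1\eps\int_{\Gamma^{4\eps}\setminus\Ocal}|v-v_1|\le\frac{Cs}\eps\int_{\Gamma^{4\eps}}b^\sharp\le Cs\,\Ecal/\delta .
\]
It remains to bound $\int\zeta\phi\,(|Lv_1|-|Lv|)$ by the right-hand side of \eqref{compeq}.

Step 3. Write \eqref{L} as $Lv(y)=\int\int_{v(y')}^{v(y)}\mathcal K(y,y',\xi)\,d\xi\,dy'$. The kernel is $\eps^{-n-2}$ times a smooth function of $y$, $y'$, $\xi$ and $\eps^{-1}\exp_y^{-1}y'$. The field $\exp_y^{-1}y'$ vanishes on the diagonal, and $(Y_i(y),Y_i(y'))$ is tangent to the diagonal. The derivative of the former along the latter is therefore $O(|y-y'|)$. If $J_\Psi=1+O(s)$ denotes the Jacobian, it follows that
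\[
\big|\mathcal K(\Psi y,\Psi y',\xi)J_\Psi(y')-\mathcal K(y,y',\xi)\big|\le Cs\,\eps^{-n-2}\,\one_{\{|y-y'|<2\eps\}} .
\]
With $D(y)=\eps^{-n-2}\int_{B(y,2\eps)}|v(y')-v(y)|\,dy'$, we deduce that $|(Lv_1)\circ\Psi-Lv|\le CsD$ and $|Lv|\le CD$. We change variables and use $\phi\circ\Psi\le\phi$, to obtain
\[
\int\zeta\phi\,(|Lv_1|-|Lv|)\le Cs\int(\zeta\circ\Psi)\,e^{-\lambda t}D+C\int(\zeta\circ\Psi-\zeta)_+\,e^{-\lambda t}D .
\]
Both integrands vanish outside $\Ocal\cup\Gamma^{3\eps+As}$, and $e^{-\lambda t}\le C$ on that set since $\lambda\delta\le1$.

We split the first integral into three parts. On $\Ocal\setminus\Gamma^{2\eps}$, integration of $|\nabla v|$ along geodesics bounds it by $C\int_\Ocal e^{-\lambda t}|\nabla v|$. On $\Gamma^{2\eps}$ we have $D\le C/\eps$, so this part is at most $C\le C\Ecal/\delta$. On the remaining set $D\le Cb^\sharp$, and \eqref{b2} applies. The second integrand is supported in that remaining set, and $(\zeta\circ\Psi-\zeta)_+\le1\wedge(As/\eps)$. By \eqref{b2}, the second integral is at most $C\,(1\wedge\frac s\eps)(\eps+s)\,\Ecal/\delta\le Cs\,\Ecal/\delta$.
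\end{proof}

From now on, $V^\pm$ and $R$ are the functions associated with $\Psi=\Psi^0_{A\delta}$.

\begin{lemma}[Estimates on the barriers]\label{barr}
For every $t_*\in[0,T]$,
\[
\int_{\Ocal\cap\{t\le T+1\}}\big(\delta|\nabla v|+V^+-V^-+R\big)\le C\Ecal,\qquad
\int_{\Ocal\cap\{|t-t_*|\le A\delta\}}(V^+-V^-)\le C\delta\,\Ecal .
\]
\end{lemma}

\begin{proof}
Take $\phi=e^{-\lambda t}$. By \eqref{adj}, $L_\xi^*\phi\ge(c_0\lambda-C)\phi\ge\frac12c_0\lambda\phi$ when $\lambda$ is large and $\lambda\delta\le1$. Apply \eqref{compeq} to each of the flows $\Psi^i_s$, divide by $s$, and let $s\to0$. Fatou's lemma gives
\[
\lambda\int_\Ocal e^{-\lambda t}|Y_i\cdot\nabla v|\le C\Big(\int_\Ocal e^{-\lambda t}|\nabla v|+\frac\Ecal\delta\Big).
\]
The $Y_i$ span the tangent spaces, and the integral on the right is finite. We can thus fix $\lambda$, independently of $\delta$, so that $\int_\Ocal e^{-\lambda t}|\nabla v|\le C\Ecal/\delta$. Then \eqref{compeq} with $s=A\delta$ yields $\int_\Ocal e^{-\lambda t}(V^+-V^-+R)\le C\Ecal$, which proves the first estimate.

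Next take $\phi=e^{-\lambda t}/(1+e^{(t-t_*)/\delta})$. Since $\eps=\delta^2$, \eqref{adj} gives
\[
L_\xi^*\phi\ge c\,\delta^{-1}\one_{\{|t-t_*|\le A\delta\}}-Ce^{-\lambda t}.
\]
The second estimate now follows from \eqref{compeq} and the bounds just proved.
\end{proof}

\section{Entropies adapted to the barriers}\label{sec4}

\subsection{Averaging and local estimates}

Let $x^*=\Psi^0_\delta(x)$. By \eqref{inward}, $B(x^*,3\delta)\subset\Ocal$ for $x\in M$. For a bounded function $F$, set
\begin{gather*}
\overline F(x)=\int F\big(\exp_{x^*}(\delta z)\big)\varphi(z)\,dz=\int\rho(x,y)F(y)\,dy,\\
\osc_xF=\delta^{-2n-2}\iint_{B(x^*,3\delta)^2}|F(y)-F(y')|\,dy\,dy' .
\end{gather*}
The kernel $\rho(x,\cdot)$ is supported in $B(x^*,\delta)\subset B(x,A\delta)$, and the derivatives of $\rho$ of order $j$ are $O(\delta^{-n-1-j})$.

\begin{lemma}[Averaging]\label{av}
For $x\in M$ and $j=1,2$,
\begin{gather}
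\sup_{B(x,\delta)}|\nabla^j\overline F|\le C_*\delta^{-j}\osc_xF,\label{av1}\\
\big|Z\cdot\nabla\overline F-\overline{L_{Z,\theta}F}\,\big|(x)\le C_*(\theta+\|Z\|_{C^2})\osc_xF .\label{av2}
\end{gather}
\end{lemma}

\begin{proof}
The left-hand sides do not change when we subtract from $F$ its mean over $B(x^*,3\delta)$, and they involve $F$ only in that ball. Thus \eqref{av1} follows from the bounds on $\rho$. The expression in \eqref{av2} is the integral of $F$ against
\[
\big(Z(x)\cdot\nabla_x\rho+\dive_y(\rho Z)\big)-\big(L^*_{Z,\theta}\,\rho(x,\cdot)+\dive_y(\rho Z)\big).
\]
The first bracket is $O(\|Z\|_{C^1}\delta^{-n-1})$, because the derivative of $\exp_{x^*}^{-1}y$ along $(Z(x),Z(y))$ is $O(\|Z\|_{C^1}\delta)$ on the support of $\rho$. The second is $O((\theta+\|Z\|_{C^2})\,\eps\,\delta^{-n-3})$ by \eqref{adj}, and $\eps=\delta^2$.
\end{proof}

We treat the upper barrier and write $V=V^+$. Let $\nu_x$ be the image of the measure $\rho(x,y)\,dy$ under $V$, and define
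\begin{gather*}
g(x,\xi)=\overline{\one_{\{V<\xi\}}}(x),\qquad G(x,k)=\int_{-a}^kg(x,\xi)\,d\xi=\overline{(k-V)_+}(x),\\
m(x,k)=\overline{L(V\wedge k)}(x)+\overline R(x),\qquad r(x)=\delta+\osc_xV+\overline R(x).
\end{gather*}
The function $g$ is smooth in $x$ and nondecreasing in $\xi$, and $\del_\xi g=\nu_x$. The convex function $G(x,\cdot)$ is our entropy, $m$ is the dissipation of the barrier, and $r$ is a remainder. Since
\begin{equation}\label{coarea}
\int_{-a}^a\osc_x\one_{\{V<\xi\}}\,d\xi=\osc_xV\le r(x),
\end{equation}
estimate \eqref{av1} gives
\begin{equation}\label{gder}
\sup_{B(x,\delta)}|\nabla g(\cdot,\xi)|\le C/\delta,\qquad
\int_{-a}^a\sup_{B(x,\delta)}|\nabla^jg(\cdot,\xi)|\,d\xi\le C\delta^{-j}r(x)\quad(j=1,2).
\end{equation}
We also introduce the probability measure $d\Pi_x=\rho(x,y)\varphi(z)\,dz\,dy$. Let $S_k$ be the set of $(y,z)$ for which exactly one of $V(y)$, $V(y_z)$ is less than $k$.

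\begin{lemma}[Entropy balance for the barrier]\label{bal}
For $x\in M$ and all $k$,
\begin{gather}
\Big|\int_{-a}^kX\cdot\nabla g(x,\xi)\,d\xi+m(x,k)\Big|\le Cr(x),\label{bal1}\\
m(x,k)\ge\frac\Lambda{2\eps}\int_{S_k}|V(y_z)-k|\,d\Pi_x\ge0 .\label{bal2}
\end{gather}
Moreover,
\begin{equation}\label{bal3}
\int_Mr+\int_\Sigma G(x,u_B(x))\le C\Ecal .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{L}, $\int_{-a}^kL_\xi\one_{\{V<\xi\}}\,d\xi=-L(V\wedge k)$. Apply \eqref{av2} with $Z=X(\cdot,\xi)$, $\theta=\Lambda$ and $F=\one_{\{V<\xi\}}$, and integrate in $\xi$. In view of \eqref{coarea}, this proves \eqref{bal1}.

For $y\in\Ocal$, formula \eqref{L} shows that
\[
L(V\wedge k)(y)=
\begin{cases}
LV(y)+\eps^{-1}\int\int_k^{V(y_z)\vee k}w\,d\xi\,\varphi\,dz,& V(y)<k,\\[3pt]
\eps^{-1}\int\int_{V(y_z)\wedge k}^kw\,d\xi\,\varphi\,dz,& V(y)\ge k .
\end{cases}
\]
Since $LV+R\ge0$, $R\ge0$ and $w\ge\Lambda/2$, we obtain \eqref{bal2}.

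Poincar\'e's inequality gives $\osc_xV\le C\delta^{-n-1}\int_{B(x^*,3\delta)}(\delta|\nabla v|+V^+-V^-)$. Hence $\int_Mr\le C\Ecal$ by Lemma~\ref{barr}. Finally, let $x\in\Sigma$ and $\rho(x,y)\ne0$. Then $|x-y|<A\delta$, so $y\notin\Psi(\Ocal)$ by \eqref{inward}. Therefore $V(y)\ge v_1(y)=b(\Psi^{-1}y)\ge u_B(x)-C\beta(x)$, by \eqref{b1}. It follows that $G(x,u_B(x))\le C\beta(x)$, and \eqref{bal3} is proved.
\end{proof}

For an interval $I\subset[-a,a]$, let $\Theta_I(\xi)=\dist(\xi,\RR\setminus I)$ be the tent function over $I$. The following inequality replaces the Cauchy--Schwarz inequality of the model in the introduction.

\begin{lemma}[Absorption inequality]\label{key}
There is a constant $C_1\ge1$, independent of $\Lambda$, with the following property. If $\Lambda$ is large enough, then for every $x\in M$, every closed interval $I\subset[-a,a]$ and every $p\in I$,
\begin{equation}\label{keyeq}
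\int_I|\nabla g(x,\xi)|\,d\xi\le\frac{C_1}\Lambda\,m(x,p)+\frac{C_1}\eps\int\Theta_I\,d\nu_x+Cr(x).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{av2} with $\theta=0$ and with fields $Z$ such that $Z(x)$ runs over an orthonormal basis and $\|Z\|_{C^2}\le C_*$. We get
\[
|\nabla\overline F(x)|\le\frac{C_*}\eps\int|F(y)-F(y_z)|\,d\Pi_x+C_*\osc_xF .
\]
Take $F=\one_{\{V<\xi\}}$ and integrate over $\xi\in I$. If $l(\alpha,\alpha')$ denotes the length of the part of $I$ between $\alpha$ and $\alpha'$, the result is
\begin{equation}\label{k1}
\int_I|\nabla g|\,d\xi\le\frac{C_*}\eps\int l\big(V(y),V(y_z)\big)\,d\Pi_x+Cr .
\end{equation}
Let $k$ be the midpoint of $I$. If $\alpha,\alpha'$ are on the same side of $k$, then $l(\alpha,\alpha')=|\Theta_I(\alpha)-\Theta_I(\alpha')|$. In any case, $l(\alpha,\alpha')\le2\Theta_I(k)\le2\Theta_I(\alpha')+2|\alpha'-k|$. Consequently
\[
l\big(V(y),V(y_z)\big)\le\Theta_I(V(y))+2\Theta_I(V(y_z))+2|V(y_z)-k|\,\one_{S_k}.
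\]
The integral of the first term against $\Pi_x$ is $\int\Theta_I\,d\nu_x$. By \eqref{av2} with $Z=0$, $\theta=1$ and $F=\Theta_I(V)$, the integral of $\Theta_I(V(y_z))$ differs from this by at most $C\eps r$. The last term is controlled by \eqref{bal2}. Thus \eqref{k1} becomes
\[
\int_I|\nabla g|\,d\xi\le\frac{3C_*}\eps\int\Theta_I\,d\nu_x+\frac{4C_*}\Lambda\,m(x,k)+Cr .
\]
By \eqref{bal1} at the levels $k$ and $p$, we have $m(x,k)\le m(x,p)+\|X\|_\infty\int_I|\nabla g|\,d\xi+Cr$. If $\Lambda\ge8C_*\|X\|_\infty$, the term containing $\nabla g$ is absorbed into the left-hand side.
\end{proof}

The substitution $u\to-u$, $\omega(\xi)\to-\omega(-\xi)$, $Q_{K,e}(\xi,\xi')\to-Q_{K,e}(-\xi,-\xi')$ preserves all our assumptions, and $-V^-$ then plays the role of $V^+$. Every estimate for $G$ therefore has a counterpart for $G^-(x,k)=\overline{(V^--k)_+}(x)$. Since $V^-\le v\le V^+$, and by the second estimate in Lemma~\ref{barr},
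\begin{equation}\label{sand}
|k-\overline v|\le G(\cdot,k)+G^-(\cdot,k)+\overline{V^+-V^-},\qquad
\sup_{0\le t\le T}\int_{\Hcal_t}\overline{V^+-V^-}\le C\Ecal .
\end{equation}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{wp}]
Step 1. Let $\mu$ be an entropy measure-valued solution. Let $\phi(t)$ be smooth and nonincreasing, with $0\le\phi\le1$ and $\phi=0$ near $t=T$. In the first line of \eqref{ent}, take $\psi=\phi\,\rho(\cdot,y)$ and $k=V(y)$, and integrate in $y$. We find
\[
\int_M\int\int_{-a}^uX\cdot\nabla(\phi g)\,d\xi\,d\mu_x(u)\,dx+C_u\int_\Sigma\phi\,G(x,u_B)\ge0 .
\]
By \eqref{bal1} and $m\ge0$, the innermost integral is at most $-c_0|\phi'|G(x,u)+Cr$. So \eqref{bal3} gives $\int_M|\phi'|\int G\,d\mu_x\,dx\le C(1+C_u)\Ecal$. The same holds for $G^-$. Since $\phi$ is arbitrary, \eqref{sand} implies
\begin{equation}\label{exact}
\int_{\Hcal_t}\int|u-\overline v(x)|\,d\mu_x(u)\le C(1+C_u)\,\Ecal\qquad\text{for almost every }t .
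\end{equation}
The smooth function $\overline v$ does not depend on $\mu$, and $\Ecal\to0$ as $\delta\to0$. Hence $\overline v$ converges in $C([0,T];L^1(N))$ to some $u$, and $\mu_x$ is the Dirac mass at $u(x)$.

Step 2. It remains to construct one measure-valued solution. Let $\mu$ be a Young measure generated on $M$ by the functions $v$ along a sequence $\delta\to0$. By monotonicity, $L(v\vee k)\le0$ in $\Ocal$. For $\psi$ as in Definition~\ref{sol}, it follows that
\[
\int_{\Mt}\int_k^{v\vee k}L_\xi^*(\one_\Ocal\psi)\,d\xi\,dy\le0 .
\]
By \eqref{adj0}, we have $L_\xi^*(\one_\Ocal\psi)\ge L_\xi^*\psi$ in $\Ocal$. Outside $\Ocal$, we have $L_\xi^*(\one_\Ocal\psi)(y)\ge-C\eps^{-1}\one_{\Gamma^\eps}(y)\sup_{B(y,\eps)}\psi$. Moreover, $(b(y)-k)_+\le(u_B(x)-k)_++C\beta(x)$ for every $x\in\Gamma\cap B(y,\delta)$. Averaging over these $x$ and using \eqref{ahl} and \eqref{b1}, we obtain
\[
\int_\Ocal\int_k^{v\vee k}L_\xi^*\psi\,d\xi\,dy\le C\int_\Sigma\psi\,(u_B-k)_++C_\psi\,\Ecal .
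\]
By \eqref{adj}, $L_\xi^*\psi\to-X\cdot\nabla\psi$ uniformly on $M$, and $L_\xi^*\psi=0$ for $t\ge T$ when $\delta$ is small. In the limit we get the first line of \eqref{ent} with $C_u=C$. The second line follows by symmetry.
\end{proof}

In particular, \eqref{exact} holds for the entropy solution with $C_u=C$. By continuity in time,
\begin{equation}\label{uv}
\sup_{0\le t\le T}\|u-\overline v\|_{L^1(\Hcal_t)}\le C\Ecal .
\end{equation}

\section{Global estimates and error analysis}\label{sec5}

\subsection{Convex decomposition and local entropy inequalities}

For $e\in\del^0K$, define
\[
\ut_{K,e}=u_K+\frac{q_{K,e}(u_K)-Q_{K,e}(u_K,u_{K_e})}{2\ell_e},
\]
with $\ut_{K,e}=u_K$ if $\ell_e=0$. We use the same formula for fictitious cells. Since $Q_{K,e}$ is consistent, monotone and $\ell_e$-Lipschitz, $\ut_{K,e}$ lies between $u_K$ and $(u_K+u_{K_e})/2$. Let $I_{K,e}$ be the closed interval with endpoints $u_K$ and $\ut_{K,e}$. Geometric compatibility and Stokes' theorem give $q_K^+-q_K^-+\sum_eq_{K,e}=0$, so that \eqref{scheme} takes the form
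\begin{equation}\label{scheme2}
q_K^+(u_K^+)-q_K^+(u_K)=\sum_{e\in\del^0K}2\ell_e(\ut_{K,e}-u_K).
\end{equation}

\begin{lemma}[Inequality for the cells]\label{cell}
The scheme is well defined, with values in $[-a,a]$. For every bounded nondecreasing function $f$,
\[
\int_{u_K}^{u_K^+}f\,(q_K^+)'\,d\xi\le\sum_{e\in\del^0K}2\ell_e\int_{u_K}^{\ut_{K,e}}f\,d\xi .
\]
\end{lemma}

\begin{proof}
Suppose that the values at time $t_j$ lie in $[-a,a]$. Write $q=q_K^+$, $c_K=\inf q'$ and $\lambda_e=2\ell_e/c_K$, so that $\sum\lambda_e\le1$ by \eqref{CFL}. The number $s_e=q(u_K)+c_K(\ut_{K,e}-u_K)$ lies between $q(u_K)$ and $q(\ut_{K,e})$. Equation \eqref{scheme2} reads
\[
q(u_K^+)=\Big(1-\sum\lambda_e\Big)q(u_K)+\sum\lambda_es_e ,
\]
and thus determines $u_K^+\in[-a,a]$. The function $P(s)=\int_{q(u_K)}^sf\circ q^{-1}$ is convex and vanishes at $q(u_K)$. Hence $P(q(u_K^+))\le\sum\lambda_eP(s_e)$. Finally,
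\[
P(s_e)=c_K\int_{u_K}^{\ut_{K,e}}f\Big(q^{-1}\big(q(u_K)+c_K(\xi-u_K)\big)\Big)d\xi\le c_K\int_{u_K}^{\ut_{K,e}}f(\xi)\,d\xi,
\]
because the argument of $f$ lies between $u_K$ and $\xi$. This holds for either order of the limits.
\end{proof}

\begin{lemma}[Dissipation on the faces]\label{face}
Let $e\in\del^0K$ and $K'=K_e$. For every bounded nondecreasing function $f$,
\[
2\ell_e\int_{u_K}^{\ut_{K,e}}f\,d\xi+2\ell_e\int_{u_{K'}}^{\ut_{K',e}}f\,d\xi+\int_{u_K}^{u_{K'}}f\,q_{K,e}'\,d\xi
\le-\ell_e\int\big(\Theta_{I_{K,e}}+\Theta_{I_{K',e}}\big)\,df .
\]
\end{lemma}

\begin{proof}
Both sides are symmetric in $K$ and $K'$, so we may assume $u_K\le u_{K'}$. Then $u_K\le\ut_{K,e}\le\ut_{K',e}\le u_{K'}$. On $[u_K,u_{K'}]$, consider
\[
\Phi(\xi)=q_{K,e}(\xi)-Q_{K,e}(u_K,u_{K'})-2\ell_e(\ut_{K,e}-\xi)_+-2\ell_e(\xi-\ut_{K',e})_+ .
\]
This function vanishes at both endpoints, by the definition of $\ut_{K,e}$ and $\ut_{K',e}$. The left-hand side of the lemma equals $\int f\,\Phi'\,d\xi=-\int\Phi\,df$.

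For $\xi<\xi'$, the increment $q_{K,e}(\xi')-q_{K,e}(\xi)$ is the difference of $Q_{K,e}(\xi',\xi')-Q_{K,e}(\xi,\xi')$ and $Q_{K,e}(\xi,\xi)-Q_{K,e}(\xi,\xi')$. Both numbers belong to $[0,\ell_e(\xi'-\xi)]$, so $|q_{K,e}'|\le\ell_e$. It follows that $\Phi\ge\ell_e(\xi-u_K)$ on $I_{K,e}$ and $\Phi\ge\ell_e(u_{K'}-\xi)$ on $I_{K',e}$. Between these intervals, $\Phi=Q_{K,e}(\xi,\xi)-Q_{K,e}(u_K,u_{K'})\ge0$ by monotonicity. Hence $\Phi\ge\ell_e(\Theta_{I_{K,e}}+\Theta_{I_{K',e}})$.
\end{proof}

\subsection{Proof of the error estimate}

We now fix $\Lambda\ge5C_1C_0^2$, large enough for the preceding sections.

\begin{lemma}[Global entropy estimate]\label{global}
If $5C_1h\le\eps$ and $\kappa\le\delta$, then $\int_{\Hcal_{t_j}}G(x,u^h)\le C\Ecal$ for every $j$.
\end{lemma}

\begin{proof}
Let $\Gcal(x,k)=\int_{-a}^kg(x,\xi)X(x,\xi)\,d\xi$ and $\Gcal^0=dt(\Gcal)$. Then $c_0G\le\Gcal^0\le|\Gcal|\le CG$, and \eqref{bal1} gives $\dive\Gcal(\cdot,k)\le Cr-m(\cdot,k)$ in $M$. Let $g_K(\xi)$ be the mean of $g(\cdot,\xi)$ over $e_K^+$ with respect to area. For a vertical face, let $g_e=\int g\,d\pi_e$ and $\nu_e=\del_\xi g_e$. The functions $g_K$ and $g_e$ are nondecreasing.

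Step 1: the cells. Apply the divergence theorem to $\Gcal(\cdot,u_K)$ in $K$, to get
\begin{align*}
\int_{e_K^+}\Gcal^0(x,u_K^+)-\int_{e_K^-}\Gcal^0(x,u_K)
\le{}&\int_{u_K}^{u_K^+}\int_{e_K^+}gX^0\,dS\,d\xi-\sum_{e\in\del^0K}\int_e\Gcal(x,u_K)\cdot n_K\\
&+\int_K\big(Cr-m(x,u_K)\big).
\end{align*}
We replace $g$ by $g_K$ in the first term on the right. On $e_K^+$, the difference $g-g_K$ has mean zero and size $O(h_K/\delta)$, while $X^0$ varies by $O(h_K)$. Also, $|e_K^+|\,|u_K^+-u_K|\le C\sum_e\ell_e$ by \eqref{scheme2}. In view of \eqref{CFL} and \eqref{mesh}, the error is at most $Ch_K^2\delta^{-1}\sum_e\ell_e\le C\delta|K|\le C\int_Kr$. Lemma~\ref{cell} with $f=g_K$ now gives
\begin{equation}\label{s1}
\int_{e_K^+}\Gcal^0(x,u_K^+)-\int_{e_K^-}\Gcal^0(x,u_K)\le\sum_{e\in\del^0K}F_{K,e}+\int_K\big(Cr-m(x,u_K)\big),
\end{equation}
where
\[
F_{K,e}=2\ell_e\int_{u_K}^{\ut_{K,e}}g_K\,d\xi-\int_e\Gcal(x,u_K)\cdot n_K .
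\]

Step 2: the faces. Set
\[
W_{K,e}=2\ell_e\int_{I_{K,e}}|g_K-g_e|\,d\xi-\ell_e\int\Theta_{I_{K,e}}\,d\nu_e .
\]
For an interior face and $K'=K_e$, we have
\[
F_{K,e}+F_{K',e}=2\ell_e\int_{u_K}^{\ut_{K,e}}g_K\,d\xi+2\ell_e\int_{u_{K'}}^{\ut_{K',e}}g_{K'}\,d\xi+\int_{u_K}^{u_{K'}}\int_eg\,X\cdot n_K\,dS\,d\xi .
\]
The measure in \eqref{kappa} has total mass zero. Therefore $\int_egX\cdot n_K\,dS$ differs from $g_eq_{K,e}'$ by at most $\kappa|e|$ times the oscillation of $g(\cdot,\xi)$ on $e$. By \eqref{gder} and $\kappa\le\delta$, this error has integral in $\xi$ at most $Ch_K|e|\inf_Kr$. Lemma~\ref{face} with $f=g_e$ then yields
\begin{equation}\label{s2}
F_{K,e}+F_{K',e}\le W_{K,e}+W_{K',e}+Ch_K|e|\inf_Kr .
\end{equation}

If $e\subset\del^0M$, then $u_{K'}=u_B^h$ on $e$, and we write
\[
F_{K,e}=2\ell_e\int_{u_K}^{\ut_{K,e}}g_K\,d\xi+\int_{u_K}^{u_{K'}}\int_eg\,X\cdot n_K\,dS\,d\xi-\int_e\Gcal(x,u_{K'})\cdot n_K .
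\]
Replacing $g$ by $g_e$ in the middle term costs at most $C|e|h/\delta\le C\delta|e|$. We apply Lemma~\ref{face} again, and observe that
\[
-2\ell_e\int_{u_{K'}}^{\ut_{K',e}}g_e\,d\xi\le2\ell_e\int_{-a}^{u_{K'}}g_e\,d\xi\le2C_0\int_eG(x,u_{K'}).
\]
This gives
\begin{equation}\label{s3}
F_{K,e}\le W_{K,e}+C\int_e\big(\delta+G(x,u_B^h)\big).
\end{equation}

Step 3: absorption. Fix $x\in K$, write $I=I_{K,e}$, and let $\chi(\xi)=\sup_{x'\in\overline K}|g(x',\xi)-g(x,\xi)|$. Then $|g_K-g_e|\le2\chi$. Integrating by parts and using $|\Theta_I'|\le\one_I$, we also have $\int\Theta_I\,d\nu_e\ge\int\Theta_I\,d\nu_x-\int_I\chi$. Taylor's formula, \eqref{gder} and $h_K\le\delta^2$ give
\[
\int_I\chi\,d\xi\le h_K\int_I|\nabla g(x,\xi)|\,d\xi+Ch_Kr(x).
\]
We now apply Lemma~\ref{key} with $p=u_K$:
\begin{align*}
W_{K,e}&\le\ell_e\Big(5h_K\int_I|\nabla g(x,\xi)|\,d\xi-\int\Theta_I\,d\nu_x+Ch_Kr(x)\Big)\\
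&\le\ell_eh_K\Big(\frac{5C_1}\Lambda m(x,u_K)+Cr(x)\Big)+\ell_e\Big(\frac{5C_1h_K}\eps-1\Big)\int\Theta_I\,d\nu_x .
\end{align*}
The last term is nonpositive. We average over $x\in K$ and sum over $e$. Since $h_K\sum_e\ell_e\le C_0^2|K|$ and $\Lambda\ge5C_1C_0^2$, we obtain
\begin{equation}\label{s4}
\sum_{e\in\del^0K}W_{K,e}\le\int_K\big(m(x,u_K)+Cr\big).
\end{equation}

Step 4: summation. Sum \eqref{s1} over the cells below $\Hcal_{t_j}$, and insert \eqref{s2}, \eqref{s3} and \eqref{s4}. The terms containing $m$ cancel, and the last term of \eqref{s2} is summed by means of \eqref{mesh}. We are left with
\[
c_0\int_{\Hcal_{t_j}}G(x,u^h)\le C\int_Mr+C\int_\Sigma\big(\delta+G(x,u_B^h)\big).
\]
Taking face means is a bounded operation on $L^1(\Sigma)$, and $b$ varies by at most $Ch/\delta\le C\delta$ on each face. Thus \eqref{b1} gives $\|u_B^h-u_B\|_{L^1(\Sigma)}\le C\|u_B-b\|_{L^1(\Sigma)}+C\delta\le C\Ecal$. Since $G$ is $1$-Lipschitz in its second argument, \eqref{bal3} completes the proof.
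\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The scheme is well defined by Lemma~\ref{cell}. Choose $\delta=(5C_1)^{1/2}\eta$. If $\delta>\delta_0$, then \eqref{err} follows from $|u^h-u|\le2a$. Otherwise, Lemma~\ref{global} and its counterpart for $G^-$ apply, and \eqref{sand} gives
\[
\|u^h-\overline v\|_{L^1(\Hcal_{t_j})}\le C\Ecal\qquad(0\le j\le J).
\]
By \eqref{av1}, $\overline v$ varies by at most $Ch/\delta\le C\delta$ on each cell. For $t_j<t<t_{j+1}$, the second condition in \eqref{mesh} therefore implies
\[
\int_{K\cap\Hcal_t}|u_K-\overline v|\le C_0\int_{e_K^-}\big(|u_K-\overline v|+C\delta\big).
\]
Summing over the cells of the slab, we find $\|u^h-\overline v\|_{L^1(\Hcal_t)}\le C\Ecal$ for every $t$. Together with \eqref{uv}, this is \eqref{err} with $C'=3A'(5C_1)^{1/2}$.
\end{proof}

\begin{remark}[The Euclidean Cauchy problem]\rm
Periodic problems correspond to $N=\Nt=\RR^n/\mathbb Z^n$. The proof also covers $\del_tu+\dive f(u)=0$ in $\RR^n$, with compactly supported data, on prismatic meshes satisfying \eqref{CFL} and \eqref{mesh} with time steps at least $ch$. Indeed, $u$ and $u^h$ then vanish outside a fixed ball for $t\le T$. Cut out a large cube and identify its opposite sides. The cells that are cut may violate \eqref{CFL} or the first part of \eqref{mesh}. These conditions, however, are used only in cells having a face across which $u^h$ jumps.
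\end{remark}

\section*{Appendix}

The following example shows that both terms in \eqref{intro} are needed. For $\sigma=0$ it is the classical example behind the sharpness of $h^{1/2}$; see \cite{TT}.

\paragraph{Example}
Consider $\del_tu+\del_{x_1}u=0$ on $N=\RR^2/\mathbb Z^2$, with $T=1/8$ and $u_0=\one_{\{0<x_1<1/2\}}$. Let $1/\Delta x$ be an even integer, $\Delta t=\Delta x/8$ and $0\le\sigma\le1/2$. Divide $N$ by the lines $x_1\in\Delta x\,\mathbb Z$, the lines $x_2\in2\Delta x\,\mathbb Z$, and the curves
\[
x_2=(2i+1)\Delta x+\sigma\Delta x\sin^2(\pi x_1/\Delta x),\qquad i\in\mathbb Z,
\]
and take prisms of height $\Delta t$ as cells. The spatial cells have areas $(1\pm\sigma/2)\Delta x^2$, in alternate rows. The total flux through each face between two rows is zero, and we take $Q=0$ there. On the other faces we take the upwind flux. Then \eqref{CFL} and \eqref{mesh} hold uniformly, $h\simeq\Delta x$, and $\sigma\le\kappa\le2\sigma$.

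In each row, \eqref{scheme} is the one-dimensional upwind scheme with Courant number $\lambda_\pm=T/(1\pm\sigma/2)$. Hence $u^h(T,x)=\mathbb E\,u_0(x_1-S\Delta x)$, where $S$ is binomial with parameters $1/\Delta x$ and $\lambda_\pm$. The exact solution takes only the values $0$ and $1$, so the $L^1$ error in the variable $x_1$ equals $2\,\mathbb E\dist(S\Delta x-T,\mathbb Z)$. The mean of $S\Delta x$ is $\lambda_\pm$, and $\sigma/20\le|\lambda_\pm-T|\le1/24$. By the central limit theorem, with probability bounded below, $S\Delta x$ lies at a distance between $\Delta x^{1/2}$ and $2\Delta x^{1/2}$ from its mean, on the side away from $T$. Every row has height at least $\Delta x/2$. We conclude that, for small $\Delta x$ and uniformly in $\sigma$,
\[
\|u^h-u\|_{L^1(\Hcal_T)}\ge c\,(h^{1/2}+\kappa).
\]
In particular, for fixed $\sigma>0$ the scheme does not converge to the entropy solution, so the curvature condition of \cite{GL} cannot be dropped.

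\end{document}
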